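\documentclass[12pt]{article}
\usepackage[a4paper, margin=0.98in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\PK{{\mathbb P}^1(K)}
\def\eps{{\varepsilon}}
\def\hh{{\hat h}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{Circles through five points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-40pt}
\begin{abstract}
We show that any $m$ points in $\R^2$ determine $O(m^{3-c})$ circles that contain at least five of the points, for an absolute constant $c>0$.
With four in place of five there can be $\Theta(m^3)$ such circles, and to our knowledge no subcubic bound was known with any fixed number in place of five.
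We deduce that $m$ points and $n$ circles have $O(m^{3/5+\alpha}n^{4/5-2\alpha}+m+n)$ incidences, for some $\alpha>0$.
In particular, the number of incidences is $O(n)$ already for $n\ge m^{3-\beta}$, for some $\beta>0$, whereas the earlier bounds become linear only at $n=m^3$.
All these statements are false for parabolas.
The proof studies the tangent lines of the circles, measuring their directions in all the absolute values of a number field.
\end{abstract}

\section{Introduction}\label{sec:intro}
In the 1860s Sylvester asked how many lines can pass through three out of $m$ points in the plane.
This \emph{orchard problem} was solved for large $m$ by Green and Tao \cite{GT}.
Call a curve \emph{$k$-rich} if it contains at least $k$ of the given points.
For lines, the order of magnitude does not depend on $k$: two points determine a line, and for every fixed $k\ge2$ a grid has $\Theta(m^2)$ lines that are $k$-rich.
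For circles the corresponding trivial bound is $O(m^3)$.
Lin, Makhul, Mojarrad, Schicho, Swanepoel, and de Zeeuw \cite{LMMSSZ} solved the orchard problem for circles, showing that the maximum number of circles through exactly four points is $m^3/24-O(m^2)$.
The extremal sets come from subgroups of ellipses and of circular cubics.

This leaves the question whether the trivial bound can be attained for larger $k$, as it can for lines.
That question is one end of the point-circle incidence problem.
Write $I(P,C)$ for the number of incidences between a set $P$ of $m$ points and a set $C$ of $n$ circles.
Clarkson et al.\ \cite{CEGSW} proved $I(P,C)=O(m^{3/5}n^{4/5}+m+n)$.
A series of papers \cite{AS,ANPPSS,MT,JJMT} led to $O(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n)$, and the recent cutting theorem of Chan and Zheng \cite{CZ} gives
\begin{equation}\label{eq:CZ}
I(P,C)=O\left(m^{2/3}n^{2/3}+m^{8/15}n^{37/45+\eps}+m+n\right)
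\end{equation}
for any $\eps>0$.
It is conjectured that the second term can be dropped, at the cost of a subpolynomial factor in the first (see, e.g., \cite{Sh}).
This would give $m^{2+o(1)}$ for the number of $k$-rich circles, when $k$ is a large constant.
However, each of the bounds above becomes $O(n)$ only when $n$ reaches $m^3$, so for fixed $k$ they give nothing beyond $O(m^3)$.

There is a reason for this.
The proofs apply equally to the parabolas $y=ax^2+bx+c$.
The $n=k^3l^3$ parabolas with positive integer coefficients $a\le l$, $b\le kl$, $c\le k^2l$ each contain $k$ of the $m=3k^3l$ points of $\{1,\dots,k\}\times\{1,\dots,3k^2l\}$.
Thus there can be $\Theta(m^3)$ parabolas that are $k$-rich for any fixed $k$, and $\Omega(m^{1/2}n^{5/6})$ point-parabola incidences.

\paragraph{Rich circles.}
Our main theorem shows that the trivial bound for circles is attained only for $k=3$ and $k=4$.

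\begin{theorem}\label{thm:main1}
There is a constant $c>0$ such that any set of $m$ points in $\R^2$ determines $O(m^{3-c})$ circles that contain at least five of the points.
\end{theorem}

No general position assumption is needed.
We have not computed $c$, and the value that the proof gives is very small.
Inverting a grid produces $\Omega(m^2)$ circles that are $5$-rich, and the correct exponent remains open.

\paragraph{Point-circle incidences.}
From Theorem \ref{thm:main1} we obtain the following incidence bound.

\begin{theorem}\label{thm:main2}
There is a constant $\alpha>0$ such that, for any set $P$ of $m$ points and any set $C$ of $n$ circles in $\R^2$,
\[I(P,C)=O\left(m^{3/5+\alpha}n^{4/5-2\alpha}+m+n\right).\]
\end{theorem}

With $\beta=25\alpha/(1+10\alpha)$, this gives the optimal bound $O(n)$ for all $n\ge m^{3-\beta}$.
At $n=m^{3-\beta}$ the bound \eqref{eq:CZ} exceeds $nm^{8\beta/45}$, and parabolas can have $\Omega(nm^{\beta/6})$ incidences.
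So in this range circles have polynomially fewer incidences than parabolas, and no argument that treats the two families alike can reach our bound.
The improvement is confined to very unbalanced configurations.
For $n$ well below $m^{3-\beta}$, Theorem \ref{thm:main2} is weaker than \eqref{eq:CZ}, and we do not prove the full incidence conjecture.

\paragraph{Tangents and bisectors.}
Our use of tangents resembles an idea in the work of Sharir, Smorodinsky, Valculescu, and de Zeeuw \cite{SSVZ} on point-line distances, which builds on Sz\'ekely \cite{Sz}.
They study circles through their tangent lines, and they control the many circles that share a pair of tangents by the angular bisectors of that pair.
We use a similar observation about the tangents at two \emph{points} $z,w$ of a circle: their angular bisectors are parallel and perpendicular to the line $zw$, whatever the circle is.
For five points on a circle, this expresses ten chord directions in terms of five tangent directions.
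If nearly $m^3$ circles are $5$-rich, we show that these relations almost force the tangent direction at a point to depend on that point alone.
Here ``almost'' refers to the height of algebraic numbers.
A rigidity argument then produces a M\"obius transformation that lowers the heights of most of the points, which is impossible if they were minimal to begin with.
Theorem \ref{thm:main2} follows by the multigraph argument of \cite{Sz,SSVZ}, with Theorem \ref{thm:main1} handling the edges of high multiplicity.

The use of heights is taken from two recent manuscripts of OpenAI \cite{O1,O2}, on pinned distances and unit distances.
In particular, \cite{O2} also specializes to a number field, passes to an extremal subconfiguration, exploits small mutual information, and ends with an algebraic obstruction on a complete bipartite pattern.
Those papers concern circles with a prescribed radius or prescribed centers, and their results do not bound the number of rich circles.
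Our conditioning step is an energy increment in the style of Tao \cite{Tao}, and the averaging that follows it is in the spirit of Garland's method \cite{Ga}.
The rigidity step adapts a theorem of Bolker and Roth \cite{BR}.

\paragraph{Outline.}
Section \ref{sec:prelims} collects the tools and the geometric facts that we use.
Section \ref{sec:tangents} contains the core of the proof, the statement about tangent directions.
Theorem \ref{thm:main1} is proved in Section \ref{sec:five}, and Theorem \ref{thm:main2} in Section \ref{sec:inc}.

\section{Preliminaries}\label{sec:prelims}

Implied constants are absolute unless stated otherwise. In particular, they never depend on the number field.

\subsection{Inequalities}\label{subsec:ineq}

We need the crossing lemma for multigraphs \cite{Sz}, and the uniform convexity of $L^p$ in the form given by Ball, Carlen, and Lieb \cite{BCL}.

\begin{theorem}[Sz\'ekely]\label{thm:crossing}
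A multigraph with $N$ vertices and edge multiplicity at most $\mu$ that can be drawn with $X$ crossings has $O(\mu^{1/3}N^{2/3}X^{1/3}+\mu N)$ edges.
\end{theorem}

\begin{theorem}[Ball-Carlen-Lieb]\label{thm:BCL}
For $1<p\le2$ and $x,y\in L^p$,
\[\|x\|_p^2+(p-1)\|y\|_p^2\le\tfrac12\left(\|x+y\|_p^2+\|x-y\|_p^2\right).\]
\end{theorem}

All our random variables take finitely many values.
We write $\Ent$ for entropy and $\MI$ for mutual information, with natural logarithms.
A \emph{copy of $Y$ given $W$} is a new random variable that, conditionally on $W$, has the same law as $Y$ and is independent of all variables defined so far.
Let $P$ be a set of size $m$.
The \emph{deficiency} of a random tuple $Y\in P^k$ given $W$ is
\[\df(Y\mid W)=k\log m-\Ent(Y\mid W)\ge0.\]

\begin{lemma}\label{lem:entropy}
Let $Y=(Y',Y'')$ be a random tuple of elements of $P$.\\
$(a)$ Each of $\df(Y'\mid W)$, $\df(Y''\mid Y',W)$, and $\MI(Y';Y''\mid W)$ is at most $\df(Y\mid W)$.\\
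$(b)$ We have $\df(Y\mid W,Z)=\df(Y\mid W)+\MI(Y;Z\mid W)$.\\
$(c)$ Replacing $Y''$ by $r$ copies of $Y''$ given $(Y',W)$ multiplies $\df(Y\mid W)$ by at most $r$.\\
$(d)$ If $V$ is a random element of $P$, and $S$ is a set of size at most $m^{4/5}$ determined by $W$, then $\Pr(V\in S)\le5(\df(V\mid W)+1)/\log m$.
\end{lemma}
\begin{proof}
Parts $(a)$ and $(c)$ follow from the chain rule $\df(Y\mid W)=\df(Y'\mid W)+\df(Y''\mid Y',W)$, and $(b)$ is the definition of mutual information.
For $(d)$, put $\pi=\Pr(V\in S)$. Then $\Ent(V\mid W)\le\log2+\frac45\pi\log m+(1-\pi)\log m$.
\end{proof}

\subsection{Heights}\label{subsec:heights}

We refer to \cite[Chapter 1]{BG} for the following background.
Let $K\subset\C$ be a number field that is closed under complex conjugation, and let $\PK=K\cup\{\infty\}$.
For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value that extends the usual or the $p$-adic one on $\Q$, and let $w_v=[K_v:\Q_v]/[K:\Q]$.
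The product formula states that $\sum_vw_v\log|z|_v=0$ for $z\ne0$.
The \emph{height} of $z\in K$ is $h(z)=\sum_vw_v\log\max\{1,|z|_v\}$, and $h(\infty)=0$. We put $\hh=1+h$.
We have $h(\bar z)=h(z)$, and
\begin{equation}\label{eq:L1}
2h(z)=\sum_vw_v\bigl|\log|z|_v\bigr|\qquad(z\ne0,\infty).
\end{equation}
If some numbers satisfy $\hh\le R$, then the value of a fixed rational function (over $\Q$) of these numbers satisfies $\hh=O(R)$.
So does any root of a nonzero polynomial of degree at most two that has these numbers as coefficients.

The following is a consequence of a theorem of Zhang \cite{Zh}, which says that the points of small height on a subvariety of a torus lie in finitely many torsion cosets contained in it (see also \cite[Theorem 4.2.2]{BG}).

\begin{theorem}[Zhang]\label{thm:zhang}
For every nonzero $Q\in\Z[x_1,\dots,x_k]$ there are $h_0>0$ and a finite set $E\subset\Z^k\setminus\{0\}$ with the following property.
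If $x_1,\dots,x_k$ are nonzero algebraic numbers of height at most $h_0$ and $Q(x_1,\dots,x_k)=0$, then $\prod_ix_i^{e_i}=1$ for some $e\in E$.
\end{theorem}

Let $\|\cdot\|_v$ be the Euclidean norm on $K_v^2$ if $v$ is archimedean, and the maximum norm otherwise.
Put $\kappa_v=\log2$ in the first case and $\kappa_v=0$ in the second, so that $\sum_vw_v\kappa_v=\log2$.
Represent $z\in K$ by $\vec z=(z,1)$ and $\infty$ by $(1,0)$, and write $[z,w]=\det(\vec z,\vec w)$.
For distinct $z,w\in\PK$ define
\[\ell_v(z,w)=\log\frac{\|\vec z\|_v\|\vec w\|_v}{|[z,w]|_v}\ge0.\]
Then $e^{-\ell_v}$ is the chordal metric at $v$.
The triangle inequality and the product formula give
\begin{equation}\label{eq:chordal}
\min\{\ell_v(z,w),\ell_v(z,w')\}\le\ell_v(w,w')+\kappa_v,
\qquad
\sum_vw_v\ell_v(z,w)\le\hh(z)+\hh(w).
\end{equation}

A \emph{frame} is a M\"obius transformation with coefficients in $K$.
For frames $F,G$, let $g$ be a matrix of $FG^{-1}$, with operator norms $\|g\|_v$, and set
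\[\dist(F,G)=\sum_vw_v\log\frac{\|g\|_v^2}{|\det g|_v}=2\sum_vw_v\log\|g\|_v.\]
The logarithm in the first sum is the distance between $F^{-1}o$ and $G^{-1}o$, where $o$ is the base point of hyperbolic $3$-space if $v$ is archimedean, and of the suitably scaled Bruhat-Tits tree of $K_v$ otherwise \cite[Chapter II]{Se}.
In particular, $\dist$ is a pseudometric.

\begin{lemma}\label{lem:frames}
$(a)$ For all $z\in\PK$ we have $\hh(Fz)\le\hh(Gz)+\dist(F,G)+1$.\\
$(b)$ If $\hh(Fz)\le R$ and $\hh(Gz)\le R$ for three distinct points $z$, then $\dist(F,G)=O(R)$.\\
$(c)$ For $R>0$, any finite set of frames has a random partition in which any two frames $F,G$ lie in the same part with probability $\exp(-\dist(F,G)/R)$.
\end{lemma}
\begin{proof}
Part $(a)$ follows by summing $\log\|gx\|_v\le\log\|g\|_v+\log\|x\|_v$ over the places.
In $(b)$, the map $FG^{-1}$ is determined by three points and their images, so it has a matrix whose entries have height $O(R)$.

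For $(c)$, the distance between two points of a tree is the total length of the edges that separate them.
The distance between two points of hyperbolic space is the measure of the set of planes that separate them (Crofton's formula, see \cite{Ro}).
Hence we can give each bipartition $\pi$ of our finite set a weight $c_\pi\ge0$, so that $\dist(F,G)$ is the total weight of the bipartitions that separate $F$ from $G$.
Select each $\pi$ independently with probability $1-e^{-c_\pi/R}$, and take the common refinement.
\end{proof}

\subsection{Geometric facts}\label{subsec:geom}

We identify $\R^2$ with $\C$.
Until the end of Section \ref{sec:five}, a line together with $\infty$ counts as a circle, so that frames map circles to circles.

For distinct points put $s(z,w)=[z,w]/\overline{[z,w]}$.
If $z,w$ are finite and the line $zw$ has inclination $\theta$, then $s(z,w)=e^{2i\theta}$, and we call this number the \emph{direction} of the line. Note that $s(z,\infty)=1$.
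For a finite point $z$ of a circle $\Gamma$, let $t_\Gamma(z)$ be the direction of the tangent line at $z$.
If $\Gamma$ is a line with direction $s$, put $t_\Gamma(\infty)=1/s$.
We write $t(p;a,b)=t_\Gamma(p)$, where $\Gamma$ is the circle through $p,a,b$.
Finally, let $\iota_p(z)=1/(z-p)$, and let $\iota_\infty$ be the identity.
The first identity below is the bisector property from the introduction.

\begin{lemma}\label{lem:bisector}
For distinct points $p,a,b$ on a circle $\Gamma$,
\[s(a,b)^2=t_\Gamma(a)\,t_\Gamma(b),\qquad
t(p;a,b)=\frac{s(p,a)\,s(p,b)}{s(a,b)}=\frac1{s(\iota_pa,\iota_pb)}.\]
\end{lemma}
\begin{proof}
If $\Gamma$ has center $o$ and radius $\rho$, then $\bar z-\bar o=\rho^2/(z-o)$ on $\Gamma$.
Hence $s(z,w)=-(z-o)(w-o)/\rho^2$ and $t_\Gamma(z)=-(z-o)^2/\rho^2$, which gives the first two equalities.
The last one follows from $\iota_pa-\iota_pb=(b-a)/((a-p)(b-p))$.
The cases where $\Gamma$ is a line, or one of the points is $\infty$, are immediate from the conventions.
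\end{proof}

\begin{lemma}\label{lem:twocircles}
If two distinct circles each contain three points of $\PK$ with $\hh\le R$, then any common point $z\in\PK$ satisfies $\hh(z)=O(R)$.
\end{lemma}
\begin{proof}
The frame that sends three points to their complex conjugates agrees with conjugation exactly on the circle through them.
So the two circles give distinct frames $F,G$, with coefficients of height $O(R)$, such that $Fz=Gz$.
This is a nontrivial equation of degree at most two in $z$.
\end{proof}

The next lemma recovers points from the angles between the circles that they span.
An \emph{$r$-pattern} consists of distinct points $p,p',a_1,\dots,a_r,b_1,\dots,b_r$ of $\PK$, such that no circle contains two of the $a_i$ and two of the $b_j$, and no circle through $p$ or $p'$ contains three of the $a_i$ or three of the $b_j$.

\begin{lemma}\label{lem:rigid}
There is a constant $r\ge5$ with the following property.
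Suppose that an $r$-pattern satisfies
\[h\left(\frac{t(q;a_i,b_j)}{t(q;a_1,b_1)}\right)\le R\qquad\text{for all $i,j$ and both $q\in\{p,p'\}$.}\]
Let $F$ be the frame that sends $a_1,a_2,a_3$ to $0,1,\infty$. Then $\hh(Fa_i)=O(R)$ and $\hh(Fb_j)=O(R)$ for all $i,j$.
\end{lemma}
\begin{proof}
For a given $q\in\{p,p'\}$, give each of the $2r$ points $z=a_i,b_j$ the coordinates $x_z=\iota_qz$ and $y_z=s(\iota_qa_1,\iota_qb_1)\,\overline{\iota_qz}$.
By Lemma \ref{lem:bisector}, the nonzero numbers
\[\sigma(a,b)=\frac{x_a-x_b}{y_a-y_b}\qquad(a=a_i,\ b=b_j)\]
have height at most $R$.

We first show that $R$ is at least a positive constant.
The entries of a $5\times5$ submatrix of $\sigma$ are $25$ fixed rational functions of $20$ variables, so they satisfy a fixed nonzero polynomial $Q$ with integer coefficients.
Take $h_0$ and $E$ from Theorem \ref{thm:zhang}, and suppose that $R\le h_0$.
Color each $5\times5$ submatrix by a vector $e\in E$ that gives a relation among its entries.
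Let $k_0$ be the largest absolute value of an entry of a vector in $E$.
If $r$ is large enough, the product Ramsey theorem \cite{GRS} gives $k_0+5$ rows and $k_0+5$ columns on which all $5\times5$ submatrices have the same color $e$.
Choose $(i,j)$ with $k=e_{ij}\ne0$.
Fix the first $i-1$ and the last $5-i$ of these rows, and likewise the first $j-1$ and the last $5-j$ columns.
On the remaining $k_0+1$ rows and columns, the relation says that $\sigma(a,b)^k$ is a function of $a$ times a function of $b$.
So for two of these columns $b,b'$, the ratio $\sigma(a,b)/\sigma(a,b')$ takes at most $|k|$ values, and two rows $a,a'$ give the same value.
This says that the cross-ratio of $a,a',b,b'$ equals its conjugate, so these points are concyclic, which is excluded.
Hence $R>h_0$, and it is enough to prove the bound $O(R+1)$.

Next we show that for at least one $q$, the $2r$ points $\iota_qa_i,\iota_qb_j$ do not lie on a conic.
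Otherwise, let $f(z,\bar z)=0$ and $g(z,\bar z)=0$ be real conics for $q=p$ and $q=p'$.
Each contains five points with no three collinear, so it is irreducible over $\C$.
It is not a circle, so it has degree exactly two in each of $z$ and $\bar z$.
After applying similarities to the two planes, we can assume that $\iota_{p'}\iota_p^{-1}$ is $z\mapsto1/z$.
The polynomial $g^*=z^2\bar z^2g(1/z,1/\bar z)$ has degree at most four and vanishes at $2r>8$ points of $f=0$, so $f$ divides $g^*$ by B\'ezout's theorem.
Comparing the degrees in each variable shows that $g^*$ is a constant multiple of $f$.
But $g^*$ has no monomial of degree less than two. So $f$ is homogeneous and therefore reducible, a contradiction.

Fix such a $q$, and identify each $z=a_i,b_j$ with $(x_z,y_z)\in K^2$.
No nonzero polynomial of degree at most two vanishes at all these points, and no three of the $a_i$, and no three of the $b_j$, are collinear.
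Consider the linear system, in unknown vectors $a_i',b_j'\in K^2$, which requires $a_i'-b_j'$ to be a multiple of $(\sigma(a_i,b_j),1)$. Equivalently,
\begin{equation}\label{eq:parallel}
\det(a_i-b_j,\;a_i'-b_j')=0\qquad\text{for all }i,j.
\end{equation}
We claim that every solution has the form $z'=\lambda z+u_0$, with $\lambda\in K$ and $u_0\in K^2$.
Subtracting the equations for different $j$ shows that $\det(b_1-b_2,a_i')$ and $\det(b_1-b_3,a_i')$ are affine functions of $a_i$.
So $a_i'=Aa_i$ for an affine map $A$, and similarly $b_j'=Bb_j$.
Put $\Psi(u,w)=\det(u-w,Au-Bw)$.
The polynomial $\Psi(u,w)-\Psi(u,b_1)-\Psi(a_1,w)$ is affine in each of $u$ and $w$, and it vanishes at all $(a_i,b_j)$, so it is zero.
Setting $w=u$ gives $\Psi(u,b_1)=-\Psi(a_1,u)$.
This polynomial of degree at most two vanishes at all $2r$ points, so it is zero, and hence $\Psi=0$.
Substituting $w=u-\xi e$, with a scalar $\xi$ and a vector $e$, now shows that $A=B$ and that the linear part of $B$ maps every $e$ to a multiple of $e$.
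This proves the claim.

It follows that \eqref{eq:parallel} has a unique solution in which $a_1'=0$ and the first coordinate of $a_2'$ is $1$.
Its first coordinates are the numbers $(x_z-x_{a_1})/(x_{a_2}-x_{a_1})$.
By Cramer's rule, they are quotients of determinants of bounded size, with entries among $0,\pm1,\pm\sigma(a_i,b_j)$, so they have height $O(R+1)$.
Each $Fz$ is a cross-ratio of these numbers, which completes the proof.
\end{proof}

\section{Tangent lines of a random circle}\label{sec:tangents}

In this section we consider five random concyclic points, any three of which have nearly maximal entropy.
We show that, after conditioning on a small amount of information, the tangent direction at one of the points is nearly determined by that point.

\begin{proposition}\label{prop:tangent}
For every $\gamma>0$ there are $\delta_0>0$ and $A\ge1$ with the following property.
Let $P\subset\PK$ have size $m$, and let $X=(X_1,\dots,X_5)$ be a random tuple of distinct concyclic points of $P$, all with $\hh\le H$.
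Suppose that any three of the $X_i$ have deficiency at most $\Delta$, where $1\le\Delta\le\delta_0\log m$.
Then there are a random variable $W$ with $\df(X_1,X_2,X_3\mid W)\le A\Delta$, and real functions $\varphi_v$, such that
\[\sum_vw_v\,\E\,\bigl|\log|t(X_1;X_2,X_3)|_v-\varphi_v(X_1,W)\bigr|\le\gamma H.\]
\end{proposition}

Throughout the section $T$ is a large number depending on $\gamma$, and
\[\eta=T^{-2},\qquad A=3^{160/\eta^2},\qquad\delta_0=\eta/(10A).\]
The implied constants do not depend on $T$.

\subsection{An initial conditioning}\label{subsec:cond}

Put $\ell_v^+(z,w)=\ell_v(z,w)$ and $\ell_v^-(z,w)=\ell_v(\bar z,\bar w)$, and write $\ell^\pm_{ij}=\ell^\pm_v(X_i,X_j)$.
Consider the set of pairs $(v,y)$, with $v$ a place and $y>0$, equipped with the measure $w_v\,dy/H$.
Let $\Phi^\pm(z,w)$ be the indicator function of $\{(v,y)\mid y<\ell_v^\pm(z,w)\}$, and write $\Phi^\pm_{ij}=\Phi^\pm(X_i,X_j)$.
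By \eqref{eq:chordal} we have $\int\Phi^\pm_{ij}\le2$.
For a random function $\Xi$ of $(v,y)$ we put $\|\Xi\|^2=\E\int\Xi^2$.
We omit the sign when a statement holds for both.

For a random variable $W$, let $\Delta(W)$ be the maximum of $1$ and the numbers $\df(X_i,X_j,X_k\mid W)$, over distinct $i,j,k$.
Call a further random variable $Z$ \emph{cheap} if $\MI(X;Z\mid W)\le2\Delta(W)$.
In that case $\Delta(W,Z)\le3\Delta(W)$, by Lemma \ref{lem:entropy}$(b)$.
Define the \emph{energy} of $W$ to be
\[\sum_{\pm}\sum_{i\ne j}\left(\bigl\|\E[\Phi^\pm_{ij}\mid W]\bigr\|^2+\bigl\|\E[\Phi^\pm_{ij}\mid X_i,W]\bigr\|^2\right)\le160.\]
Start with a constant $W$, and replace $W$ by $(W,Z)$ as long as some cheap $Z$ raises the energy by more than $\eta^2$.
This stops after at most $160/\eta^2$ steps.
We fix the resulting $W$. It satisfies $\Delta(W)\le A\Delta$, and by the Pythagorean theorem every cheap $Z$ satisfies
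\begin{equation}\label{eq:stable}
\bigl\|\E[\Phi_{ij}\mid W,Z]-\E[\Phi_{ij}\mid W]\bigr\|\le\eta,\qquad
\bigl\|\E[\Phi_{ij}\mid X_i,W,Z]-\E[\Phi_{ij}\mid X_i,W]\bigr\|\le\eta.
\end{equation}
For a set $S$ of indices, write $\E_S$ for the conditional expectation given $W$ and $X_S=(X_i)_{i\in S}$.

\begin{lemma}\label{lem:indep}
$(a)$ For distinct $i,j,k$ we have $\|\E_{ik}\Phi_{ij}-\E_i\Phi_{ij}\|^2\le2\eta$.\\
$(b)$ If $|S|\le2$ and $i\notin S$, then $\|\E_S\E_i\Phi_{ij}-\E_\emptyset\Phi_{ij}\|\le\eta$.
\end{lemma}
\begin{proof}
For $(a)$, write $\Phi_{ij}-\E_i\Phi_{ij}=\Psi(X_i,X_j,W)$, which has norm at most $\sqrt2$.
Let $Z$ be a copy of $X_j$ given $(X_i,X_k,W)$.
It is cheap, since $\MI(X;Z\mid W)=\MI(X_i,X_k;X_j\mid W)\le\Delta(W)$.
We have
\[\|\E_{ik}\Psi(X_i,X_j,W)\|^2=\E\int\Psi(X_i,X_j,W)\,\Psi(X_i,Z,W).\]
On the right we can replace the first factor by its conditional expectation given $(X_i,W,Z)$, which has norm at most $\eta$ by \eqref{eq:stable}.
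The Cauchy-Schwarz inequality gives $(a)$.

For $(b)$, let $Z$ be a copy of $X_S$ given $(X_i,W)$, which is cheap for the same reason.
Then $\E[\Phi_{ij}\mid W,Z]=\E[\E_i\Phi_{ij}\mid W,Z]$.
Since $(X_i,W,Z)$ and $(X_i,W,X_S)$ have the same law, $(b)$ is the first inequality of \eqref{eq:stable}.
\end{proof}

\subsection{A bound on close triples}\label{subsec:tails}

At each place we measure closeness against the scale
\[L_v=\sum_\pm\sum_{i<j}\E_\emptyset\,\ell^\pm_{ij},\]
which is a function of $W$. By \eqref{eq:chordal} we have $\sum_vw_vL_v\le40H$.
Pairs that are much closer than this scale may account for most of the height, but triples cannot.
We write $x_+=\max\{x,0\}$.

\begin{lemma}\label{lem:tails}
For $1\le T'\le T$, distinct $i,j,k$, and either sign,
\[\frac1H\sum_vw_v\,\E\bigl(\min\{\ell_{ij},\ell_{ik}\}-T'L_v\bigr)_+=O\bigl(1/\sqrt{T'}\bigr).\]
\end{lemma}
\begin{proof}
Let $G=\{(v,y)\mid y>T'L_v\}$, a set determined by $W$.
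By Markov's inequality, $\E_\emptyset\Phi_{ik}\le1/T'$ on $G$.
The quantity to be bounded is
\[J=\E\int_G\Phi_{ij}\Phi_{ik}=\E\int_G(\E_{ik}\Phi_{ij})\,\Phi_{ik}.\]
Let $Z',Z''$ be two copies of $X_j$ given $(X_i,X_k,W)$.
They are conditionally independent, so $Z=(Z',Z'')$ satisfies $\MI(X;Z\mid W)\le2\MI(X_i,X_k;X_j\mid W)$ and is cheap.
By the Cauchy-Schwarz inequality,
\[\frac{J^2}2\le\E\int_G(\E_{ik}\Phi_{ij})^2\,\Phi_{ik}=\E\int_G\Phi(X_i,Z')\,\Phi(X_i,Z'')\,\Phi_{ik}.\]
Lemma \ref{lem:entropy}$(d)$ gives $\Pr(Z'=Z'')\le10A\delta_0=\eta$, so this event contributes at most $2\eta$.
If $Z'\ne Z''$, let $\Theta$ be the indicator function of $\{(v,y)\in G\mid y<\ell^\pm_v(Z',Z'')+\kappa_v\}$, and otherwise let $\Theta=0$.
By \eqref{eq:chordal} we have $\int\Theta\le3$, and $\Phi(X_i,Z')\Phi(X_i,Z'')\le\Theta$ on $G$ when $Z'\ne Z''$.
Since $\Theta$ is determined by $(W,Z)$, we get from \eqref{eq:stable} that
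\[\frac{J^2}2\le2\eta+\E\int\Theta\,\E[\Phi_{ik}\mid W,Z]
\le4\eta+\E\int\Theta\,\E_\emptyset\Phi_{ik}\le4\eta+\frac3{T'}.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:tangent}}\label{subsec:prooftangent}

Let $\nu$ be the measure that gives a place $v$ and an outcome $\omega$ the weight $w_vL_v(\omega)\Pr(\omega)/H$.
Its total mass is at most $40$.
Since $L_v$ is a function of $W$, the operators $\E_S$, applied for each $v$ separately, are contractions on every $L^p(\nu)$.
On the support of $\nu$ define
\[\tilde\ell^\pm_{ij}=\ell^\pm_{ij}/L_v,\qquad\lambda_{ij}=\tilde\ell^+_{ij}-\tilde\ell^-_{ij}.\]
Note that $\int\tilde\ell^\pm_{ij}\,d\nu\le2$.
With $\psi_v(z)=\log\bigl(\|\vec z\|_v/\|\vec{\bar z}\|_v\bigr)$, we have
\[\ell^+_{ij}-\ell^-_{ij}=\psi_v(X_i)+\psi_v(X_j)-\log|s(X_i,X_j)|_v.\]
So if $\Gamma$ is the circle through the five points, the bisector identity of Lemma \ref{lem:bisector} gives
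\begin{equation}\label{eq:sum}
\lambda_{ij}=f_i+f_j,\qquad\text{where}\quad L_vf_i=\psi_v(X_i)-\tfrac12\log|t_\Gamma(X_i)|_v.
\end{equation}

\paragraph{Truncation.}
Let $\tau$ be the maximum of $\min\{\tilde\ell^\pm_{ij},\tilde\ell^\pm_{ik}\}$, over both signs and all distinct $i,j,k$.
We claim that $|\lambda_{ij}|\le3\tau$.
Indeed, at a given $(v,\omega)$ we can relabel so that $f_1\ge\dots\ge f_5$. Then
\[f_1+f_3=\min\{\lambda_{12},\lambda_{13}\}\le\tau,\qquad f_3+f_5=\max\{\lambda_{35},\lambda_{45}\}\ge-\tau.\]
This gives $|f_3|\le\tau/2$, and then $|f_i|\le3\tau/2$ for all $i$.

Put $g_{ij}=\min\{\tilde\ell^+_{ij},T\}-\min\{\tilde\ell^-_{ij},T\}$.
We have $|\lambda_{ij}-g_{ij}|\le|\lambda_{ij}|$ everywhere, and $g_{ij}=\lambda_{ij}$ outside a set of measure at most $4/T$.
So Lemma \ref{lem:tails}, with $T'=T^{2/3}$, gives
\begin{equation}\label{eq:trunc}
\|\lambda_{ij}-g_{ij}\|_1\le3\int(\tau-T')_+\,d\nu+\frac{12T'}T=O(T^{-1/3}).
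\end{equation}
From now on let $p=7/6$ and $\xi=T^{-1/7}$, and write $x\approx y$ if $\|x-y\|_p=O(\xi)$ in $L^p(\nu)$.
For distinct $i,j,k,l$, the function $g_{ij}+g_{kl}-g_{ik}-g_{jl}$ is bounded by $4T$, and it has $L^1$ norm $O(T^{-1/3})$ by \eqref{eq:sum} and \eqref{eq:trunc}.
The $p$-th power of its $L^p$ norm is therefore $O(T^{-1/6})$, that is,
\begin{equation}\label{eq:square}
g_{ij}+g_{kl}\approx g_{ik}+g_{jl}.
\end{equation}

\paragraph{Removing the dependence on single points.}
The map $\Xi\mapsto L_v^{-1}\int_0^{TL_v}\Xi(v,y)\,dy$ commutes with every $\E_S$, and it sends $\Phi^+_{ij}-\Phi^-_{ij}$ to $g_{ij}$.
By the Cauchy-Schwarz inequality, the image of $\Xi$ has norm at most $\sqrt T\,\|\Xi\|$ in $L^2(\nu)$.
Put
\[e_{ij}=\E_\emptyset g_{ij},\qquad u_{ij}=\E_ig_{ij}-e_{ij},\qquad\rho_{ij}=g_{ij}-u_{ij}-u_{ji}-e_{ij}.\]
Since $\sqrt{T\eta}\le\xi$, Lemma \ref{lem:indep} gives $\E_{ik}g_{ij}\approx u_{ij}+e_{ij}$, and $\E_Su_{ij}\approx0$ whenever $|S|\le2$ and $i\notin S$.
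Hence
\begin{equation}\label{eq:orth}
\E_{ik}\,\rho_{ij}\approx0\qquad\text{for distinct }i,j,k.
\end{equation}
Since $\rho_{ij}=\rho_{ji}$, it follows that $\E_S\rho_{ij}\approx0$ for all $S$ with $|S|\le1$.

Now substitute $g_{ij}=\rho_{ij}+u_{ij}+u_{ji}+e_{ij}$ into \eqref{eq:square}.
Applying $\E_\emptyset$ shows that the terms $e$ cancel, up to $\approx$.
Applying $\E_i$ then gives
\begin{equation}\label{eq:u}
u_{ij}\approx u_{ik}\qquad\text{for distinct }i,j,k.
\end{equation}
So the terms $u$ cancel as well, and we are left with $\rho_{ij}+\rho_{kl}\approx\rho_{ik}+\rho_{jl}$.
Applying $\E_{ij}$ and using \eqref{eq:orth}, we obtain
\begin{equation}\label{eq:opposite}
\E_{ij}\,\rho_{kl}\approx-\rho_{ij}\qquad\text{for distinct }i,j,k,l.
\end{equation}

\paragraph{Averaging over the fifth point.}
Let $M=\max\|\rho_{ij}\|_p$. By symmetry we can assume that it is attained by $\rho_{12}$.
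Put $x=(\rho_{34}+\rho_{35})/2$ and $y=(\rho_{34}-\rho_{35})/2$.
By \eqref{eq:opposite} we have $\E_{12}x\approx-\rho_{12}$, and by \eqref{eq:orth} and \eqref{eq:opposite} we have $\E_{12}\E_{34}y\approx-\rho_{12}/2$.
Thus $\|x\|_p\ge M-O(\xi)$ and $\|y\|_p\ge M/2-O(\xi)$.
But Theorem \ref{thm:BCL} gives $\|x\|_p^2+\frac16\|y\|_p^2\le M^2$.
This forces $M=O(\xi)$, so $\rho_{ij}\approx0$ for all $i,j$.

Together with \eqref{eq:u}, this gives
\[g_{12}+g_{13}-g_{23}\approx U:=2u_{12}+e_{12}+e_{13}-e_{23},\]
where $U$ depends only on $v$, $X_1$, and $W$.
By \eqref{eq:sum} and \eqref{eq:trunc}, we conclude that $\|2f_1-U\|_1=O(\xi)$.
Put $\varphi_v=2\psi_v(X_1)-L_vU$.
Where $L_v=0$ we put $\varphi_v=2\psi_v(X_1)$; there all the $\ell^\pm_{ij}$ vanish almost surely, and so $\varphi_v=\log|t_\Gamma(X_1)|_v$.
The sum in Proposition \ref{prop:tangent} now equals $H\|2f_1-U\|_1=O(T^{-1/7}H)$, which is at most $\gamma H$ for large $T$. \qed

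\section{Circles through five points}\label{sec:five}

In this section $P\subset\PK$ is a set of $m$ points, with a given family of concyclic five-element subsets, no two of which lie on the same circle.
We call these subsets \emph{pentagons}.
Any three points lie in at most one pentagon.
In Subsection \ref{subsec:local} we find frames that lower the heights on almost every pentagon, and in Subsection \ref{subsec:global} we show that a single frame does this for most of $P$.

\subsection{Lowering the heights locally}\label{subsec:local}

\begin{lemma}\label{lem:local}
There is an absolute constant $B$ such that for every $\eps>0$ there is $\delta\in(0,1/4)$ with the following property, for all $m$ sufficiently large in terms of $\eps$.
For any $H\ge1$, we can assign a frame $F_z$ to each $z\in P$, with $F_z$ the identity whenever $\hh(z)\le\eps H$, so that all but at most $m^{3-\delta}$ of the pentagons on which $\hh\le H$ satisfy
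\begin{equation}\label{eq:tight}
\hh(F_zz)\le\eps H\quad\text{and}\quad\dist(F_z,F_w)\le B\eps H\qquad\text{for all $z,w$ in the pentagon.}
\end{equation}
\end{lemma}
\begin{proof}
For a frame $F$, let $S(F)=\{z\in P\mid\hh(Fz)\le\eps H\}$.
In the first round we assign the identity to the points of $S(\mathrm{id})$.
Then, as long as some $S(F)$ contains at least $\sqrt m$ unassigned points, we assign $F$ to these points.
There are at most $\sqrt m+1$ rounds. The points that are left over receive arbitrary frames.

Given any frame $F$, call $z\in S(F)$ \emph{exceptional for $F$} if it was left over, or if at most two points of $S(F)$ were assigned in the same round as $z$.
At most $3\sqrt m+2\le m^{4/5}$ points are exceptional for $F$.
Every other $z\in S(F)$ satisfies $z\in S(F_z)$ and, by Lemma \ref{lem:frames}$(b)$, $\dist(F,F_z)\le B\eps H/4$ for a suitable constant $B$.
Call a pair $\{z,w\}$ \emph{good} if $z\in S(F_z)$, $w\in S(F_w)$, and $\dist(F_z,F_w)\le B\eps H/2$.
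Thus any two points of $S(F)$ that are not exceptional for $F$ form a good pair.

Call a circle \emph{large} if it contains more than $m^{4/5}$ points of $P$, and call two points \emph{linked} if they lie on a common large circle.
Since two circles share at most two points, there are $O(m^{1/5})$ large circles, and $O(m^{2/5})$ points lie on two of them.
We discard the $O(m^{12/5})$ pentagons that contain such a point or lie on a large circle.
In each remaining pentagon the linked pairs are disjoint, so for any two of its points there is a third that is linked to neither.
If all unlinked pairs of such a pentagon are good, then \eqref{eq:tight} follows from the triangle inequality.
Otherwise, we can order the pentagon as $(z_1,\dots,z_5)$ so that $z_1,z_2,z_3$ are pairwise unlinked and $\{z_2,z_3\}$ is not good.

It suffices to show that fewer than $m^{3-2\delta}$ pentagons with $\hh\le H$ have such an ordering.
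Suppose not. Fix one ordering for each, and let $X$ be uniformly distributed on these tuples.
Any three of the $X_i$ determine $X$, so they have deficiency at most $\Delta=2\delta\log m$.
Let $\gamma$ be a sufficiently small constant multiple of $\eps$, and take $\delta_0$, $A$, and $W$ from Proposition \ref{prop:tangent}, which applies if $2\delta\le\delta_0$.

Let $r$ be as in Lemma \ref{lem:rigid}.
Let $p,p'$ be copies of $X_1$ given $(X_2,X_3,W)$.
Next let $a_1,\dots,a_r$ be copies of $X_2$ given $(p,p',X_3,W)$.
Finally, let $b_1,\dots,b_r$ be copies of $X_3$ given $(p,p',a_1,\dots,a_r,W)$.
For $q\in\{p,p'\}$ and all $i,j$, the tuple $(q,a_i,b_j,W)$ has the same law as $(X_1,X_2,X_3,W)$.
By Lemma \ref{lem:entropy}$(c)$, the $2r+2$ new points have deficiency at most $2r^2A\Delta$ given $W$.
So by Lemma \ref{lem:entropy}$(a)$ and $(d)$, each of them has probability $O(A\delta)$ of lying in any given set of size at most $m^{4/5}$ that is determined by the others.

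A circle through some $a_i$ and some $b_j$ is not large, since these points are unlinked.
The same holds for a circle through $q$ and some $a_i$ or $b_j$.
It follows that, with probability $1-O(A\delta)$, the new points form an $r$-pattern, and neither $a_4$ nor $b_1$ is exceptional for the frame $F$ that sends $a_1,a_2,a_3$ to $0,1,\infty$.
We choose $\delta$ so small that this probability exceeds $1/2$.

By Proposition \ref{prop:tangent}, both $\log|t(q;a_i,b_j)|_v$ and $\log|t(q;a_1,b_1)|_v$ are close to the same function $\varphi_v(q,W)$. So \eqref{eq:L1} gives
\[\E\,h\left(\frac{t(q;a_i,b_j)}{t(q;a_1,b_1)}\right)\le\gamma H.\]
With probability at least $1/2$, all these $2r^2$ heights are at most $4r^2\gamma H$.
Hence, with positive probability, both events occur.
Lemma \ref{lem:rigid} then shows that $\hh(Fa_4)$ and $\hh(Fb_1)$ are $O(\gamma H)$, which is at most $\eps H$ by the choice of $\gamma$.
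So $a_4$ and $b_1$ lie in $S(F)$ and are not exceptional, and they form a good pair.
This is a contradiction, because $(a_4,b_1)$ has the same law as $(X_2,X_3)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main1}}\label{subsec:global}

\begingroup
\def\thetheorem{\ref{thm:main1}}
\begin{theorem}
There is a constant $c>0$ such that any set of $m$ points in $\R^2$ determines $O(m^{3-c})$ circles that contain at least five of the points.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup
\begin{proof}
Let $\eps_1=1/(2B+5)$, and let $\eps_2>0$ satisfy $4B\sqrt{\eps_2}\le0.01$ and $6\sqrt{\eps_2}\le\eps_1$.
Let $\delta_1,\delta_2$ be the corresponding constants from Lemma \ref{lem:local}, and put $c=\min\{\delta_1,\delta_2\}/2$.

Suppose that the theorem fails for this $c$.
The existence of distinct points and distinct circles with prescribed incidences is expressed by polynomial equations and inequalities over $\Q$.
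By the transfer principle for real closed fields, we can take the points of a counterexample to be algebraic, so that they lie in a field $K$ as in Subsection \ref{subsec:heights}.
Choose one pentagon on each $5$-rich circle, and write $N(S)$ for the number of pentagons contained in a set $S$.
Let $P$ be a subset of the points that maximizes $N(P)/|P|^{3-c}$, and put $m=|P|$ and $N=N(P)$.
This ratio is at most $m^c$, and we can take it to be as large as we like. So $m$ is as large as we like, $N\ge m^{3-c}$, and
\begin{equation}\label{eq:extremal}
N(S)\le(|S|/m)^2N\qquad\text{for all }S\subset P.
\end{equation}

For a frame $F$, let $M(F)\ge1$ be the least number such that $\hh(Fz)\le M(F)$ for at least $0.9m$ points $z\in P$.
After replacing $P$ by its image under a suitable frame, we can assume that $M=M(\mathrm{id})$ satisfies
\begin{equation}\label{eq:minimal}
M(F)>M/2\qquad\text{for every frame }F.
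\end{equation}

We first show that the heights on a typical pentagon are comparable to each other.
A pentagon has \emph{level} $k$ if the largest value of $\hh$ on it lies in $[2^{k-1},2^k)$.
It is \emph{unbalanced} if, in addition, one of its points $w$ has $\hh(w)\le\eps_12^k$.
Apply Lemma \ref{lem:local} with $\eps_1$ and $H=2^k$.
For such a point $w$, the frame $F_w$ is the identity, and $\eps_1H\ge1$.
If the pentagon satisfied \eqref{eq:tight}, then Lemma \ref{lem:frames}$(a)$ would give $\hh\le(B+2)\eps_1H<2^{k-1}$ on all its points, which is false.
So there are at most $m^{3-\delta_1}$ unbalanced pentagons of each level.

The number of levels is not bounded, so we need a second estimate.
Let $B'$ be a large constant, and let $m_k$ be the number of points with $2^k/B'\le\hh<2^k$. Then $\sum_km_k=O(m)$.
At most $m_k^3$ pentagons contain three of these points.
Any other pentagon of level $k$ has three points with $\hh<2^k/B'$, so by Lemma \ref{lem:twocircles} no two such pentagons share a point with $\hh\ge2^{k-1}$.
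Thus there are at most $m_k^3+m_k\le2m_k^3$ pentagons of level $k$.
The total number of unbalanced pentagons is at most
\[\sum_k\min\left\{m^{3-\delta_1},2m_k^3\right\}\le\sum_k\left(m^{3-\delta_1}\right)^{2/3}\left(2m_k^3\right)^{1/3}=O\left(m^{3-2\delta_1/3}\right)=o(N).\]

By \eqref{eq:extremal}, at most $0.01N$ pentagons consist entirely of points with $\hh>M$.
Every other pentagon is unbalanced or satisfies $\hh\le M/\eps_1$ on all its points.
Now apply Lemma \ref{lem:local} with $\eps_2$ and $H=M/\eps_1$.
We get frames $F_z$ such that at least $0.98N$ pentagons satisfy \eqref{eq:tight} with $\eps=\eps_2$.
These pentagons lie in $P'=\{z\in P\mid\hh(F_zz)\le\eps_2H\}$, and in particular $\eps_2H\ge1$.

Put $R=\sqrt{\eps_2}\,H$, and partition $P'$ randomly by applying Lemma \ref{lem:frames}$(c)$ to the frames $F_z$.
A pentagon that satisfies \eqref{eq:tight} lies in a single part with probability at least $1-4B\sqrt{\eps_2}\ge0.99$.
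Applying \eqref{eq:extremal} to each part $S$, we get
\[0.97\le\E\sum_S\frac{N(S)}N\le\E\sum_S\frac{|S|^2}{m^2}=\frac1{m^2}\sum_{z,w\in P'}e^{-\dist(F_z,F_w)/R}.\]
So for some $z$ the sum over $w$ is at least $0.97m$.
Since $e^{-1}<1/2$, at least $0.94m$ points $w\in P'$ satisfy $\dist(F_z,F_w)\le R$.
For these points, Lemma \ref{lem:frames}$(a)$ gives
\[\hh(F_zw)\le\eps_2H+R+1\le3\sqrt{\eps_2}\,M/\eps_1\le M/2.\]
This contradicts \eqref{eq:minimal}.
\end{proof}

\section{Incidences between points and circles}\label{sec:inc}

As in \cite{Sz,SSVZ}, we draw a multigraph along the circles and apply the crossing lemma.
Instead of joining consecutive points, we take runs of five consecutive points and choose one pair from each run.
Theorem \ref{thm:main1} allows us to make these choices so that all multiplicities are small, by way of the following lemma.

\begin{lemma}\label{lem:core}
Let $0<c'<1$, and consider a nonempty family of five-element sets, called blocks.
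Suppose that each vertex lies in at most $d$ blocks, any three vertices lie in at most one block, and any $s$ vertices contain $O(s^{3-c'})$ blocks.
Then some pair of vertices lies in at least one and at most $O(d^\gamma)$ blocks, where $\gamma=(12-4c')/(24-7c')<1/2$.
\end{lemma}
\begin{proof}
Let $N$ be the number of vertices covered by the blocks.
Call two vertices neighbors if they lie in a common block, and let $\mu$ be the least number of blocks through a pair of neighbors.
Then any two neighbors have at least $\mu$ common neighbors, and each vertex has at least $\mu$ and at most $D=4d/\mu$ neighbors.
Put $\theta=\mu^2/(6D^2)\le1$.
For a vertex $o$, let $S_o$ be the set of vertices that have at least $\theta\mu$ common neighbors with $o$.
Then $|S_o|\le D^2/(\theta\mu)=O(d^4/\mu^7)$.

There are at least $N\mu^3$ quadruples $(x,y,z,o)$ such that each of $\{x,y,z\}$ and $\{x,y,o\}$ is a triple contained in a block (we allow $z=o$).
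In such a quadruple we have $x,y\in S_o$.
Suppose that the block through $x,y,z$ has a vertex $w\notin S_o$.
We can choose $x$ in $N$ ways, its neighbors $w$ and $o$ in $D^2$ ways, their common neighbor $y$ in at most $\theta\mu$ ways, and then $z$ in three ways.
This accounts for at most $3ND^2\theta\mu=N\mu^3/2$ quadruples.
Hence some $S_o$ contains $\Omega(\mu^3)$ blocks.
This gives $\mu^3=O((d^4/\mu^7)^{3-c'})$, which is the stated bound.
\end{proof}

\begingroup
\def\thetheorem{\ref{thm:main2}}
\begin{theorem}
There is a constant $\alpha>0$ such that, for any set $P$ of $m$ points and any set $C$ of $n$ circles in $\R^2$,
\[I(P,C)=O\left(m^{3/5+\alpha}n^{4/5-2\alpha}+m+n\right).\]
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup
\begin{proof}
Write $I=I(P,C)$. We can assume that $I$ exceeds a large constant times $m+n$.
On a circle with $k$ points of $P$, choose $\lfloor k/5\rfloor$ disjoint runs of five consecutive points, and call them blocks.
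There are at least $(I-4n)/5=\Omega(I)$ blocks.

Any set $S$ of $s$ points contains $O(s^{3-c'})$ blocks, where $c'=2c/3$.
Indeed, the circles with at most $s^{c/3}$ points of $S$ contribute $O(s^{c/3}\cdot s^{3-c})$ blocks, by Theorem \ref{thm:main1}.
The other circles contribute $O(s^3/s^{2c/3})$ blocks, because each triple of points lies on at most one circle.

Put $d=\lceil I/m\rceil$.
Replace each point that lies on $k$ circles by $\lceil k/d\rceil$ vertices, and distribute the $k$ circles among these vertices, at most $d$ to each.
This gives at most $2m$ vertices.
The blocks become sets of vertices, and every nonempty subfamily satisfies the conditions of Lemma \ref{lem:core}.
We draw the vertices in generic positions in a small disk around the original point.
Inside the disk we replace the arc of each circle by two segments that meet at its vertex.
Two circles pass through at most two common disks, so the modified curves still cross $O(n^2)$ times in total.

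By Lemma \ref{lem:core}, some pair of vertices lies in at least one and at most $\mu=O(d^\gamma)$ blocks.
For each of these blocks, draw an edge between the two vertices along the arc spanned by the block.
Delete these blocks, and repeat until no block is left.
No pair is selected twice, and edges on the same circle are disjoint.
So we get a multigraph with $\Omega(I)$ edges, multiplicity at most $\mu$, and $O(n^2)$ crossings.
Theorem \ref{thm:crossing} gives
\[I=O\left((I/m)^{\gamma/3}m^{2/3}n^{2/3}+(I/m)^\gamma m\right).\]
Since $I/m$ exceeds a large constant, the second term can be absorbed into the left side. Thus $I^{3-\gamma}=O(m^{2-\gamma}n^2)$.
This is the stated bound with $\alpha=2/5-1/(3-\gamma)$, which is positive because $\gamma<1/2$.
\end{proof}

\end{document}
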